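\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Zm}{{\mathbb Z}}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\Em}{{\mathbb E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cC}{{\cal C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{{\rm Var}}

\begin{document}
\title{Non-Planar Stationary Fronts in the Asymmetric Exclusion Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exclusion process on $\Zm^d$ with an irreducible, translation
invariant kernel. Bramson and Liggett conjectured that every extremal stationary
measure varies in at most one direction. We show that this fails for every
nearest neighbor kernel with at least two biased and at least five unbiased
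coordinate directions, hence in every dimension $d\ge 7$. With long jumps it fails
in every dimension $d\ge3$. The counterexamples are interfaces between the empty
and the full state that carry a stationary step. We also bound the fluctuations of
such interfaces uniformly in time.
\end{abstract}

\section{Introduction}

The description of the stationary measures has been a basic question about the
exclusion process ever since Spitzer \cite{Spitzer} introduced it. For an
irreducible translation invariant kernel on $\Zm^d$, the stationary measures that
are themselves translation invariant are the mixtures of Bernoulli measures, and
for a symmetric kernel there are no others \cite{L76,L85}. A drift makes
stationary fronts possible. In dimension one, for kernels with a finite mean,
Bramson, Liggett and Mountford \cite{BLM} proved that the remaining extremal
stationary measures, if there are any, are the translates of a single front that
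joins the empty state to the full one. Such fronts were constructed, under various
assumptions on the kernel, in \cite{BLM,BM,FLS,L76}.

Much less is known when $d\ge2$. Bramson and Liggett \cite{BL} found all
stationary product measures: their density is a logistic function of
$\langle z,v\rangle$ for some vector $v$. More generally, given
$v\in\Rm^d\setminus\{0\}$, they call a measure $\mu$ on $\{0,1\}^{\Zm^d}$
{\it $v$-homogeneous} if for every finite $A\subset\Zm^d$ there is a continuous
function $f_A$ on $\Rm$ such that
\begin{equation}\label{v-hom}
\mu\{\eta\equiv1\hbox{ on }z+A\}=f_A(\langle z,v\rangle),\qquad z\in\Zm^d.
\end{equation}
These measures are the planar fronts of the model. In \cite[Section 1]{BL} they
state their expectation that every extremal stationary measure is $v$-homogeneous
for some $v$. This is the first step of their program for the classification of
stationary measures on $\Zm^d$. It is question (BL1) in the paper of Amir,
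Bahadoran, Busani and Saada \cite{ABBS}, where the analogous question for a cyclic
ladder is answered affirmatively. Irreducibility matters here. If the only jumps
are $e_1,\dots,e_d$, then any set closed under these jumps is a frozen
configuration, while an irreducible kernel has no frozen configurations other than
the two constant ones.

The obstacle to constructing new fronts is noise. A front between two states that
are not frozen is pushed back and forth by their fluctuations, and it may leave
every bounded region. This is what happens in dimension one: Andjel, Bramson and
Liggett \cite{ABL} showed that the nearest neighbor process started from a
zero-speed shock between two non-trivial densities converges to the even mixture
of the two end states. Simulations in dimension two \cite{ACJL} indicate that
mixing along the front reduces the fluctuations. In this paper we prove that
enough mixing stops them, and we use this to disprove the conjecture of Bramson
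and Liggett.

Let $p$ be a probability on $\Zm^d\setminus\{0\}$, $d\ge3$. We assume that $p$ is
irreducible in the sense of \cite{BL}: the random walk with steps $p$ can go from
any site to any other. The exclusion process has the generator
\begin{equation}\label{gen}
Lf(\eta)=\sum_{z,w\in\Zm^d}p(w)\,\eta(z)(1-\eta(z+w))
\left[f(\eta^{z,z+w})-f(\eta)\right],
\end{equation}
where $\eta^{z,z'}$ is obtained from $\eta$ by exchanging the values at $z$ and
$z'$. Its semigroup is denoted by $S(t)$. We write the sites as
$z=(k,x,y)\in\Zm\times\Zm\times\Zm^{d-2}$ and make two assumptions. The first says
that there are two biased directions:
\begin{equation}\label{H1}
\begin{array}{c}
p(e_1)>p(-e_1)>0,\qquad p(e_2)>p(-e_2)>0,\\[2pt]
\hbox{and $w_1=w_2=0$ for every other $w$ with $p(w)>0$.}
\end{array}
\end{equation}
The second says that there are enough unbiased ones. Let $1\le n\le d-2$, and let
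$\pi:\Zm^d\to\Zm^n$ be the projection on the last $n$ coordinates. Let $Y_t$ be
the walk on $\Zm^n$ that starts at the origin and jumps by $\pi w$ at rate $p(w)$,
and set $g(t)=\Pm(Y_t=0)$. We assume that, for some choice of $n$,
\begin{equation}\label{H2}
p(w)=p(-w)\hbox{ whenever }\pi w\neq0,\qquad\hbox{and}\qquad
\int_0^\infty t\,g(t)\,dt<\infty .
\end{equation}

The planar fronts with normal $e_1$ are explicit. Put
\[
\beta=\log\frac{p(e_1)}{p(-e_1)},\qquad \rho(u)=\frac{1}{1+e^{-\beta u}},
\]
and for $\theta\in\Rm$ let $\nu_\theta$ be the product measure with density
$\rho(k+\theta)$ at the site $(k,x,y)$. By \cite[Theorem 2]{BL}, a product measure
whose odds at $z$ are proportional to $e^{\langle z,v\rangle}$ is stationary if
and only if $p(w)=e^{\langle w,v\rangle}p(-w)$ whenever $\langle w,v\rangle\ne0$.
Hence every $\nu_\theta$ is stationary. It describes a flat interface at the level
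$k=-\theta$. We denote by $\tau$ the shift $(\tau\eta)(k,x,y)=\eta(k,x+1,y)$, as
well as its action on measures. Inequalities between probability measures refer to
the stochastic order, and limits of measures are weak limits. The main result is
that two flat interfaces at different levels can be joined by a stationary step.

\begin{thm}\label{thm-main}
Let $p$ be irreducible and satisfy (\ref{H1}) and (\ref{H2}). For every
$a\in(0,1/2]$ there is an extremal stationary measure $\mu^a$ that is not
$v$-homogeneous for any $v\in\Rm^d\setminus\{0\}$. It is invariant under the
translations in $y$, it satisfies $\nu_{-a}\le\mu^a\le\tau\mu^a\le\nu_a$, and
\begin{equation}\label{ends}
\tau^x\mu^a\to\nu_{-a}\hbox{ as }x\to-\infty,\qquad
\tau^x\mu^a\to\nu_{a}\hbox{ as }x\to+\infty .
\end{equation}
\end{thm}

If $p$ is a nearest neighbor kernel with all $2d$ rates positive and with $n$
unbiased directions, then $g(t)\le Ct^{-n/2}$. After permuting and reflecting the
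axes, the theorem therefore applies to every such kernel with at least two biased
and at least five unbiased directions. No rate has to be small or large. We may
also take $n=d-2$ and symmetric rates $p(0,0,y)\asymp|y|^{-n-\alpha}$,
$0<\alpha<2$. Then $g(t)\le Ct^{-n/\alpha}$, and (\ref{H2}) holds when
$d-2>2\alpha$. This gives counterexamples in every dimension $d\ge3$, and
counterexamples with a finite mean in every dimension $d\ge5$. We do not settle
the conjecture for $d=2$, nor for finite range kernels with $d\le6$, and we do not
claim that the threshold $d=7$ is sharp.

The proof adapts a normalization from the work of Berestycki, Constantin and Ryzhik
\cite{BCR} on non-planar fronts in reactive flows. It is part of their way of
producing a front without knowing its shape. They hold the approximate solutions
at an intermediate value at the origin, pass to the limit, and exclude a constant
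limit by integrating the equation \cite[Sections 2 and 3]{BCR}. In our problem the
interface $\nu_\theta$ carries a current $j(\theta)$ in the direction $e_2$, and
$j(\theta)>j(\pm a)$ for $|\theta|<a$. The conservation of mass shows that the
current of the limit is at most $j(a)$, which excludes the intermediate flat
interfaces. For a random system this is not enough, since the limit could be
$(\nu_{-a}+\nu_a)/2$, as in \cite{ABL}. To exclude this we control
perturbations by an $L^1$--$L^\infty$ decay estimate that
holds whatever the advection is. In \cite[Section 4]{BCR} a similar estimate,
attributed there to Fannjiang, Kiselev and Ryzhik, comes from a Nash inequality.
Here a perturbation is a second class particle. Its motion in the biased
directions depends on the unknown configuration, but its projection on the
unbiased directions is exactly the walk $Y_t$.

This decay gives our second result, a bound for the initial value problem that is
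uniform in time. Fix $a\in(0,1/2]$. Let $\cM$ be the set of probability measures
$\mu$ that are invariant under the translations in $y$ and satisfy
$\nu_{-a}\le\mu\le\nu_a$. The position of the interface above $(x,y)$ is measured
by the excess mass of the column,
\begin{equation}\label{def-h}
h(x,y)=\lim_{M\to\infty}h^M(x,y),\qquad
h^M(x,y)=\sum_{|k|\le M}\Big(\eta(k,x,y)-\frac12\Big).
\end{equation}
We identify $\Zm^n$ with the set of $y\in\Zm^{d-2}$ whose first $d-2-n$
coordinates vanish. For a finite non-empty set $B\subset\Zm^n$ and for $b\ge1$ we
put
\[
h_B(x)=\frac1{|B|}\sum_{y\in B}h(x,y),\qquad
\eps(b)=\int_0^\infty(1+s)\min\Big(\frac1b,\,g(s)\Big)ds .
\]
By (\ref{H2}) and dominated convergence, $\eps(b)\to0$ as $b\to\infty$.

\begin{thm}\label{thm-var}
Assume (\ref{H1}) and (\ref{H2}). There is a constant $C$, depending only on
$\beta$, such that for every product measure $\mu_0\in\cM$, all $t\ge0$, all
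$x\in\Zm$ and all finite non-empty $B\subset\Zm^n$,
\begin{equation}\label{var-bd}
\Var_{\mu_0S(t)}\big(h_B(x)\big)\le C\eps(|B|).
\end{equation}
\end{thm}

For nearest neighbor kernels the right side is of the order $|B|^{-(n-4)/n}$.

The third result characterizes $\mu^a$ and shows that the dynamics selects it. Let
$B_N=[-N,N]^n\cap\Zm^n$. We call $\mu$ a {\it centered front} if $\mu\in\cM$ is
stationary, has the limits (\ref{ends}), and $h_{B_N}(0)\to0$ in $L^1(\mu)$ as
$N\to\infty$. The {\it step measure} is the product measure with density
\begin{equation}\label{step}
\rho(k+a\,{\rm sgn}\,x)\quad\hbox{at the site }(k,x,y),\qquad {\rm sgn}\,0=0 .
\end{equation}

\begin{thm}\label{thm-conv}
Under the assumptions of Theorem \ref{thm-main}, $\mu^a$ is the only centered
front. If $\mu_0$ is the step measure, then
\[
\frac1T\int_0^T\mu_0S(t)\,dt\to\mu^a\quad\hbox{as }T\to\infty .
\]
\end{thm}

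Section \ref{sec:step} contains the a priori bounds for the process started from
the step measure. In Section \ref{sec:limit} we pass to the limit and prove
Theorems \ref{thm-main} and \ref{thm-conv}. Both sections take Theorem
\ref{thm-var} for granted. It is proved in Section \ref{sec:var}, using only the
elementary facts that precede Proposition \ref{prop-step}.

\section{The problem with step initial data}\label{sec:step}

We begin with some standard facts, for which we refer to
\cite[Chapters I and VIII]{L85}. Attach to every ordered pair $(z,z+w)$ a Poisson
clock of rate $p(w)$. When it rings, the smaller of the two values $\eta(z)$,
$\eta(z+w)$ is put at $z$ and the larger at $z+w$. This defines the process
(\ref{gen}). Running two configurations with the same clocks defines the
{\it basic coupling}. Both processes are Feller, so limit points of their time
averages are stationary. The basic coupling preserves the order of configurations,
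and hence $S(t)$ preserves the stochastic order. It follows that the compact
convex set $\cM$ is mapped into itself by $S(t)$. It is also invariant under
$\tau$.

Since $a\le1/2$, every $\mu\in\cM$ satisfies
\begin{equation}\label{tails}
\mu\{\eta(k,x,y)=1\}\le e^{\beta(k+1/2)},\qquad
\mu\{\eta(k,x,y)=0\}\le e^{-\beta(k-1/2)} .
\end{equation}
Therefore the limit in (\ref{def-h}) exists almost surely, and
\begin{equation}\label{h-tail}
\|h(x,y)-h^M(x,y)\|_{L^2(\mu)}\le Ce^{-\beta M/2},\qquad\mu\in\cM .
\end{equation}
Here and below $C$ denotes constants that depend only on $\beta$. In particular,
the integrals of $h_B(x)$, of its square, and of the square of its negative part
$[h_B(x)]_-$ are continuous functions of $\mu\in\cM$. The mean excess mass of a
flat interface,
\[
H(\theta)=\int h(0,0)\,d\nu_\theta
=\lim_{M\to\infty}\sum_{|k|\le M}\Big(\rho(k+\theta)-\frac12\Big),
\]
is continuous, odd and strictly increasing in $\theta$.

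The current from the plane $x$ to the plane $x+1$, per unit volume in $y$, is
\[
J_x(\mu)=\sum_{k\in\Zm}\int\Big[p(e_2)\,\eta(z_k)(1-\eta(z_k+e_2))
-p(-e_2)\,\eta(z_k+e_2)(1-\eta(z_k))\Big]d\mu,
\]
where $z_k=(k,x,0)$. By (\ref{tails}) the series converges uniformly on $\cM$, so
$J_x$ is bounded, affine and continuous there. The current of a flat interface is
the even function
\begin{equation}\label{def-j}
j(\theta)=J_0(\nu_\theta)=\frac{p(e_2)-p(-e_2)}{4}
\sum_{k\in\Zm}\frac{1}{\cosh^2\big(\beta(k+\theta)/2\big)} .
\end{equation}
Finally, let $\Theta$ be the involution $(\Theta\eta)(z)=1-\eta(-z)$.

\begin{prop}\label{prop-step}
Let $\mu_0$ be the step measure (\ref{step}), and let $\mu_t=\mu_0S(t)$. Then
$\mu_t\in\cM$, $\mu_t\le\tau\mu_t$, and $\mu_t$ is invariant under $\Theta$. For
all $t\ge0$, all $x\ge0$ and all finite non-empty $B\subset\Zm^n$ we have
\begin{equation}\label{pin}
\int h_B(0)^2\,d\mu_t\le C\eps(|B|),\qquad
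\int[h_B(x)]_-^2\,d\mu_t\le C\eps(|B|).
\end{equation}
Moreover, for all $T>0$,
\begin{equation}\label{flux-bd}
\frac1T\int_0^TJ_{-1}(\mu_t)\,dt\le j(a).
\end{equation}
\end{prop}
{\bf Proof.} We first locate the step by symmetry, and then bound the current by
the conservation of mass.

{\bf Step 1. The normalization.} Comparing densities, we see that $\mu_0\in\cM$
and $\mu_0\le\tau\mu_0$. Both properties are preserved by $S(t)$. A jump of a
particle of $\eta$ from $z$ to $z+w$ is a jump of a particle of $\Theta\eta$ from
$-z-w$ to $-z$, so $\Theta$ commutes with $S(t)$. As $1-\rho(-u)=\rho(u)$, the
measure $\mu_0$ is invariant under $\Theta$, and hence so is $\mu_t$. The function
$h(0,0)$ changes sign under $\Theta$. Using also $\mu_t\le\tau\mu_t$ and the
invariance in $y$, we get
\[
\int h_B(0)\,d\mu_t=0,\qquad\int h_B(x)\,d\mu_t\ge0\quad\hbox{for }x\ge0 .
\]
Each integral in (\ref{pin}) is thus at most the corresponding variance, and
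(\ref{pin}) follows from Theorem \ref{thm-var}.

{\bf Step 2. The current.} We need the following form of the conservation law.

\begin{lemma}\label{lem-cons}
For every $\mu\in\cM$, $x\in\Zm$ and $T>0$,
\begin{equation}\label{cons}
\int h(x,0)\,d(\mu S(T))-\int h(x,0)\,d\mu
=\int_0^T\big[J_{x-1}(\mu S(t))-J_x(\mu S(t))\big]dt .
\end{equation}
\end{lemma}
{\bf Proof.} We integrate $Lh^M(x,0)$ against $\mu S(t)$. For a jump $w$ with
$w_1=w_2=0$, the mean rate at which particles enter the column equals the mean
rate at which they leave it, by the invariance in $y$. The jumps $\pm e_1$ change
$h^M(x,0)$ only at the two ends of the column, and contribute $O(e^{-\beta M})$ by
(\ref{tails}). The jumps $\pm e_2$ contribute the terms with $|k|\le M$ of
$J_{x-1}-J_x$. It remains to integrate in $t$ and let $M\to\infty$. $\Box$

Now let $r_t(x)=\int h(x,0)\,d\mu_t-H(-a)$. Then $r_t(x)\ge0$, because
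$\mu_t\ge\nu_{-a}$, and $r_0(x)=0$ for $x<0$. Summing (\ref{cons}) over
$-N<x\le-1$ gives
\[
0\le\sum_{-N<x\le-1}r_T(x)=\int_0^T\big[J_{-N}(\mu_t)-J_{-1}(\mu_t)\big]dt .
\]
As $N\to\infty$ we have $\tau^{-N}\mu_0\to\nu_{-a}$. By the Feller property,
$\tau^{-N}\mu_t\to\nu_{-a}$ for each $t$, and therefore
$J_{-N}(\mu_t)=J_0(\tau^{-N}\mu_t)\to j(-a)=j(a)$. Bounded convergence gives
(\ref{flux-bd}), and Proposition \ref{prop-step} is proved. $\Box$

\section{The limit and its end states}\label{sec:limit}

Let $\mu$ be any limit point, as $T\to\infty$, of the averages
$T^{-1}\int_0^T\mu_t\,dt$ of the measures in Proposition \ref{prop-step}. Then
$\mu\in\cM$ is stationary and invariant under $\Theta$, and $\mu\le\tau\mu$. The
bounds of that proposition involve only continuous affine functions on $\cM$, so
they pass to the limit:
\begin{equation}\label{pin-lim}
\int h_B(0)^2\,d\mu\le C\eps(|B|),\qquad
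\int[h_B(x)]_-^2\,d\mu\le C\eps(|B|)\quad\hbox{for }x\ge0,
\end{equation}
and $J_{-1}(\mu)\le j(a)$. By Lemma \ref{lem-cons} the current of a stationary
measure in $\cM$ does not depend on $x$. Thus
\begin{equation}\label{flux-lim}
J_x(\mu)\le j(a)\quad\hbox{for all }x\in\Zm .
\end{equation}
We have to show that (i) $\mu$ has the end states (\ref{ends}), (ii) it is the
only centered front, (iii) it is extremal, and (iv) it is not $v$-homogeneous.

Our first tool is the coupling argument of Liggett \cite{L76}, applied per unit
volume in $y$; compare \cite{ABBS,BL,BLM}. A site is a {\it discrepancy} of the
pair $(\eta,\zeta)$ if $\eta$ and $\zeta$ differ there. Two discrepancies are
{\it opposite} if $\eta-\zeta$ has different signs at them. Let $\cC$ be the set
of laws $\lambda$ of pairs $(\eta,\zeta)$ that are stationary for the basic
coupling, are invariant under the translations in $y$, and have both marginals in
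$\cM$. This set is compact. For $\lambda\in\cC$ we define
\begin{eqnarray*}
&&\delta(x)=\sum_{k}\lambda\{(k,x,0)\hbox{ is a discrepancy}\},\\
&&\omega(x)=\sum_k\sum_wp(w)\,\lambda\{(k,x,0)\hbox{ and }(k,x,0)+w
\hbox{ are opposite discrepancies}\}.
\end{eqnarray*}
By (\ref{tails}), a site at the level $k$ is a discrepancy with probability at
most $Ce^{-\beta|k|}$. Hence $\delta(x)\le C$, and both $\delta(x)$ and
$\omega(x)$ are continuous functions of $\lambda\in\cC$. We say that $\lambda$ is
{\it ordered} if almost surely $\eta\le\zeta$ or $\eta\ge\zeta$, and
{\it diagonal} if almost surely $\eta=\zeta$.

\begin{lemma}\label{lem-coupling}
Let $\lambda\in\cC$.

(a) For all integers $l<r$,
\begin{equation}\label{balance}
\sum_{l<x<r}\omega(x)\le\delta(l-1)+\delta(r+1).
\end{equation}
In particular, $\sum_x\omega(x)<\infty$.

(b) If $\omega\equiv0$, then $\lambda$ is ordered.

(c) If $\lambda$ is ordered and $h_{B_N}(0)(\eta)-h_{B_N}(0)(\zeta)\to0$ in
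$L^1(\lambda)$, then $\lambda$ is diagonal.
\end{lemma}
{\bf Proof.} (a) When the clock of $(z,z+w)$ rings, the number of discrepancies in
$\{z,z+w\}$ drops by two if these sites are opposite discrepancies, and is
unchanged otherwise. Let $D$ be the number of discrepancies in the rectangle
\[
Q=\{(k,x,0):~|k|\le M,~l\le x\le r\}.
\]
By stationarity, the mean rate of change of $D$ is zero. We list the contributions
to this rate. A clock $(z,z+w)$ with both sites in $Q$ contributes
\begin{equation}\label{annih}
-2p(w)\,\lambda\{z\hbox{ and }z+w\hbox{ are opposite discrepancies}\}.
\end{equation}
Next, let $z\in Q$ and $w_1=w_2=0$. By the invariance in $y$, the mean change at
$z$ due to the clock $(z-w,z)$ equals the mean change at $z+w$ due to the clock
$(z,z+w)$. So the clocks $(z-w,z)$ and $(z,z+w)$ together also contribute
(\ref{annih}). The remaining clocks join a site of $Q$ to a site outside $Q$ in
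one of the directions $\pm e_1$, $\pm e_2$. Such a clock increases $D$ by at most
one, and only if the outer site is a discrepancy. Their total contribution is at
most $\delta(l-1)+\delta(r+1)+C(r-l+1)e^{-\beta M}$. Letting $M\to\infty$ we get
(\ref{balance}).

(b) We use the following consequence of stationarity. Suppose that a pattern of
$(\eta,\zeta)$ on a finite set has positive probability, and that a finite
sequence of rings inside this set turns it into a second pattern. Then the second
pattern has positive probability as well. Indeed, with positive probability these
are exactly the rings that involve the set during a unit time interval.

Assume that $\lambda$ is not ordered. By irreducibility there is a chain of
distinct sites $z_0,\dots,z_\ell$ with $p(z_{i+1}-z_i)>0$, such that $z_0$ and
$z_\ell$ are opposite discrepancies with positive probability. Take such a chain
with $\ell$ minimal. Since $\omega\equiv0$, we have $\ell\ge2$. Fix a pattern of
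positive probability on the chain in which the two ends are opposite
discrepancies. No interior site is a discrepancy in this pattern, since it would
be opposite to one of the ends and $\ell$ would not be minimal. By ringing the
clocks $(z_i,z_{i+1})$ between interior sites we can arrange that the empty
interior sites precede the occupied ones. After that, either $z_1$ is empty or
$z_{\ell-1}$ is occupied. In the first case a ring of $(z_0,z_1)$ moves the
discrepancy from $z_0$ to $z_1$. In the second case a ring of
$(z_{\ell-1},z_\ell)$ moves the discrepancy from $z_\ell$ to $z_{\ell-1}$. The
sign is preserved in both cases, and this contradicts the minimality of $\ell$.

(c) For an ordered pair all discrepancies have the same sign. Together with the
invariance in $y$, this gives
\[
\delta(0)=\int\big|h_{B_N}(0)(\eta)-h_{B_N}(0)(\zeta)\big|\,d\lambda
\]
for every $N$, and so $\delta(0)=0$. Suppose that $\delta(x)=0$ for some $x$. Both
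$p(e_2)$ and $p(-e_2)$ are positive. Hence a discrepancy at $(k,x\pm1,0)$ could be
moved to $(k,x,0)$ by one ring, whether the latter site is empty or occupied.
Therefore $\delta(x\pm1)=0$. By induction $\delta\equiv0$, and $\lambda$ is
diagonal. $\Box$

The next lemma lists the possible end states. Results of this kind are proved in
\cite[Section 6]{BL}; we give a short proof of the version that we need.

\begin{lemma}\label{lem-planar}
Let $\nu\in\cM$ be stationary, and let $\tau\nu=\nu$. Then
$\nu=\int\nu_\theta\,\gamma(d\theta)$ for a probability measure $\gamma$ on
$[-a,a]$.
\end{lemma}
{\bf Proof.} Let $f(\eta)=\prod_{z\in A}\eta(z)$, with $A$ finite. By the ergodic
theorem, the averages of the translates of $f$ by $y\in B_N$ converge, $\nu$-almost
surely and in $L^1(\nu)$, to a limit $\bar f$. In the same way $h_{B_N}(0)$
converges to a limit $\bar h$. Both limits are increasing functions of the
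configuration. Under $\nu_\theta$ they are almost surely equal to the constants
$\int f\,d\nu_\theta$ and $H(\theta)$. Since $\nu_{-a}\le\nu\le\nu_a$, it follows
that $\nu$-almost surely
\begin{equation}\label{sandwich}
H(-a)\le\bar h\le H(a),\qquad \int f\,d\nu_{-a}\le\bar f\le\int f\,d\nu_a .
\end{equation}
We may thus define the random variable $\vartheta=H^{-1}(\bar h)\in[-a,a]$.

Fix $\theta\in(-a,a)$, start the basic coupling from $\nu\otimes\nu_\theta$, and
let $\lambda$ be a limit point of its time averages. Then $\lambda\in\cC$ has the
marginals $\nu$ and $\nu_\theta$ and is invariant under $\tau$. The function
$\omega$ is constant and summable, so it vanishes, and $\lambda$ is ordered by
Lemma \ref{lem-coupling}. On the event $\vartheta(\eta)<\theta$ we have
$\bar h(\eta)<\bar h(\zeta)$. This forces $\eta\le\zeta$, and hence
$\bar f(\eta)\le\int f\,d\nu_\theta$. Likewise
$\bar f(\eta)\ge\int f\,d\nu_\theta$ on the event $\vartheta(\eta)>\theta$.

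These two statements concern $\eta$ alone, and they hold $\nu$-almost surely for
all rational $\theta\in(-a,a)$ at once. By (\ref{sandwich}) and the continuity of
$\theta\mapsto\int f\,d\nu_\theta$, we conclude that
$\bar f=\int f\,d\nu_\vartheta$ almost surely. Taking expectations proves the
lemma, with $\gamma$ the law of $\vartheta$. $\Box$

The current of a flat interface depends on its position relative to the lattice.
This is the effect that holds the step together.

\begin{lemma}\label{lem-j}
The function $j$ is strictly decreasing on $[0,1/2]$.
\end{lemma}
{\bf Proof.} The series (\ref{def-j}) defines an even elliptic function of
$\theta\in{\mathbb C}$ with the periods $1$ and $2\pi i/\beta$. Modulo the periods
it has a single pole, of order two, at $\pi i/\beta$. Hence $j'$ has exactly three
zeros modulo the periods. Since $j'$ is odd, they are $0$, $1/2$ and
$1/2+\pi i/\beta$. Thus $j$ is strictly monotone on $[0,1/2]$. The Fourier
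transform of $\cosh^{-2}$ is the positive function $\pi\xi/\sinh(\pi\xi/2)$.
Therefore all Fourier coefficients of the periodic function $j$ are positive, and
its maximum on the real line is attained at $\theta=0$. $\Box$

We can now identify the two ends of $\mu$.

\begin{lemma}\label{lem-ends}
The measure $\mu$ is a centered front.
\end{lemma}
{\bf Proof.} The first bound in (\ref{pin-lim}) shows that $h_{B_N}(0)\to0$ in
$L^1(\mu)$, so only the limits (\ref{ends}) have to be checked. The sequence
$\tau^x\mu$ is stochastically increasing in $x$, and hence it has a limit $\mu^+$
as $x\to+\infty$. This limit is stationary, belongs to $\cM$, and is invariant
under $\tau$. By Lemma \ref{lem-planar}, $\mu^+=\int\nu_\theta\,\gamma(d\theta)$
with $\gamma$ carried by $[-a,a]$. It follows from (\ref{flux-lim}) that
\[
\int j(\theta)\,\gamma(d\theta)=J_0(\mu^+)=\lim_{x\to+\infty}J_x(\mu)\le j(a).
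\]
By Lemma \ref{lem-j} and the evenness of $j$, we have $j(\theta)>j(a)=j(-a)$ for
$|\theta|<a$. Therefore $\gamma$ is carried by the two points $\pm a$.

The second bound in (\ref{pin-lim}) is uniform in $x\ge0$, so it is inherited by
$\mu^+$. With Jensen's inequality this gives
\[
\gamma(\{-a\})H(a)^2\le\gamma(\{-a\})\int[h_{B_N}(0)]_-^2\,d\nu_{-a}
\le\int[h_{B_N}(0)]_-^2\,d\mu^+\le C\eps(|B_N|).
\]
The right side tends to zero as $N\to\infty$, while $H(a)>0$. Hence
$\gamma(\{-a\})=0$ and $\mu^+=\nu_a$. Finally, $\Theta$ preserves $\mu$, maps
$\nu_a$ to $\nu_{-a}$, and satisfies $\Theta\tau=\tau^{-1}\Theta$. Thus
$\tau^x\mu\to\nu_{-a}$ as $x\to-\infty$. $\Box$

Uniqueness and extremality are both consequences of the next statement.

\begin{lemma}\label{lem-diag}
If $\lambda\in\cC$ and both marginals of $\lambda$ are centered fronts, then
$\lambda$ is diagonal.
\end{lemma}
{\bf Proof.} We first show that $\delta(x)\to0$ as $x\to+\infty$. Any sequence
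tending to $+\infty$ has a subsequence $x_i$ along which $\tau^{x_i}\lambda$
converges to some $\lambda'\in\cC$. Denote by $\delta'$ and $\omega'$ the
corresponding functions. Since $\omega$ is summable,
$\omega'(x)=\lim_i\omega(x+x_i)=0$ for all $x$, and $\lambda'$ is ordered by Lemma
\ref{lem-coupling}(b). Both marginals of $\lambda'$ are equal to $\nu_a$, and
$h_{B_N}(0)\to H(a)$ in $L^1(\nu_a)$. By Lemma \ref{lem-coupling}(c), $\lambda'$
is diagonal. Hence $\delta(x_i)\to\delta'(0)=0$, which proves the claim. The same
argument applies as $x\to-\infty$.

We now let $l\to-\infty$ and $r\to+\infty$ in (\ref{balance}) and find that
$\omega\equiv0$. So $\lambda$ itself is ordered. Since $h_{B_N}(0)\to0$ in $L^1$
under both marginals, Lemma \ref{lem-coupling}(c) shows that $\lambda$ is
diagonal. $\Box$

Let $\mu'$ be any centered front, and start the basic coupling from
$\mu\otimes\mu'$. Every limit point of its time averages belongs to $\cC$ and has
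the marginals $\mu$ and $\mu'$. It is diagonal by Lemma \ref{lem-diag}, and so
$\mu'=\mu$. Thus there is exactly one centered front, which we call $\mu^a$. Since
$\mu$ was an arbitrary limit point of the averages $T^{-1}\int_0^T\mu_t\,dt$,
these averages converge to $\mu^a$. This proves Theorem \ref{thm-conv}.

The next lemma concerns all stationary measures, not only those that are invariant
in $y$.

\begin{lemma}\label{lem-extremal}
The measure $\mu=\mu^a$ is an extreme point of the set of stationary probability
measures.
\end{lemma}
{\bf Proof.} Let $(\eta_t,\zeta_t)$ be the basic coupling started from
$\mu\otimes\mu$. We have just seen that all limit points of its time averages are
diagonal. Hence, for every local function $f$,
\begin{equation}\label{merge}
\frac1T\int_0^T\Em\,|f(\eta_t)-f(\zeta_t)|\,dt\to0\quad\hbox{as }T\to\infty .
\end{equation}
Suppose that $\mu=(\mu'+\mu'')/2$ with $\mu'$ and $\mu''$ stationary. Then $\mu'$
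has a density at most $2$ with respect to $\mu$, and for every $t$
\[
\Big|\int f\,d\mu'-\int f\,d\mu\Big|
=\Big|\iint\big[S(t)f(\eta)-S(t)f(\zeta)\big]\mu'(d\eta)\mu(d\zeta)\Big|
\le2\,\Em\,|f(\eta_t)-f(\zeta_t)| .
\]
Averaging in $t$ and using (\ref{merge}), we obtain $\mu'=\mu$. $\Box$

It remains to see that the front is not planar in any direction, rational or not.

\begin{lemma}\label{lem-nonplanar}
The measure $\mu^a$ is not $v$-homogeneous for any $v\in\Rm^d\setminus\{0\}$.
\end{lemma}
{\bf Proof.} Suppose that (\ref{v-hom}) holds for $A=\{0\}$, so that
$\mu^a\{\eta(z)=1\}=f(\langle z,v\rangle)$ with $f$ continuous. By (\ref{ends}),
the density at the site $(0,x,0)$ has the two different limits $\rho(\pm a)$ as
$x\to\pm\infty$. Hence $v_2\ne0$. There are then integers $k_i\to+\infty$ and
$x_i$ such that $k_iv_1+x_iv_2\to0$. This is obvious if $v_1/v_2$ is rational, and
follows from Dirichlet's approximation theorem otherwise. By the continuity of
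$f$, the density at $(k_i,x_i,0)$ tends to the density at the origin, which is at
most $\rho(a)<1$. But this density is at least $\rho(k_i-a)$, which tends to one.
This is a contradiction. $\Box$

Lemmas \ref{lem-ends}, \ref{lem-extremal} and \ref{lem-nonplanar} together prove
Theorem \ref{thm-main}.

\section{Bounds on the fluctuations}\label{sec:var}

We now prove Theorem \ref{thm-var}. We fix $x$ and $B$. In view of (\ref{h-tail}),
it is enough to prove (\ref{var-bd}), with a constant independent of $M$, for the
local function
\[
F(\eta)=\sum_z\phi(z)\eta(z),\qquad
\phi=\frac1{|B|}{\bf 1}_{[-M,M]\times\{x\}\times B},
\]
which differs from $|B|^{-1}\sum_{y\in B}h^M(x,y)$ by a constant. We set
$f_s=S(s)F$ and
\[
m(s)=\min\Big(\frac1{|B|},\,g(s)\Big).
\]

\subsection{A decay estimate independent of the drift}

Write $\eta\cup z$ and $\eta\setminus z$ for the configuration $\eta$ with the
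value at $z$ set to one and to zero, respectively. The influence of the site $z$
on $F$ after a time $s$ is
\[
u_s(\eta,z)=f_s(\eta\cup z)-f_s(\eta\setminus z).
\]
We bound it in $L^\infty$ and in $L^1$. For $y\in\Zm^{d-2}$ we write $z+y$ for
$z+(0,0,y)$, and we put $(T_y\eta)(z)=\eta(z-y)$. Let $N_s$ be a Poisson variable
of mean $2s$, and let $q_s(i)=\Pm(N_s\ge|i|)$. Then
\begin{equation}\label{q-sum}
\sum_{i\in\Zm}q_s(i)=1+2\,\Em N_s=1+4s .
\end{equation}

\begin{lemma}\label{lem-decay}
For every configuration $\eta$, every site $z=(k',x',y')$ and every $s\ge0$,
\begin{equation}\label{u-bds}
0\le u_s(\eta,z)\le m(s),\qquad
\sum_{y\in\Zm^{d-2}}u_s(T_y\eta,z+y)\le q_s(x-x').
\end{equation}
\end{lemma}
{\bf Proof.} Run the basic coupling from $\eta\setminus z$ and $\eta\cup z$. At
every time $s$ there is exactly one discrepancy $X_s$, the second class particle,
and
\begin{equation}\label{u-rep}
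u_s(\eta,z)=\Em\,\phi(X_s).
\end{equation}
The discrepancy jumps from $X$ to $X+w$ at rate $p(w)$ if the site $X+w$ is empty,
and at rate $p(-w)$ if it is occupied. By (\ref{H2}) the two rates coincide
whenever $\pi w\neq0$. Hence the jump rates of $\pi X_s$ do not depend on the
configuration, and $\pi X_s-\pi z$ has the same law as $Y_s$. Since the walk $Y$
is symmetric, its characteristic function has the form $e^{-s\psi(\xi)}$ with
$\psi\ge0$. By Fourier inversion, $g$ is non-increasing and $\Pm(Y_s=y)\le g(s)$
for all $y\in\Zm^n$. It follows that
\[
0\le u_s(\eta,z)\le\frac1{|B|}\,\Pm(\pi X_s\in B)\le m(s).
\]

Next, the translation invariance of the dynamics and (\ref{u-rep}) give
$u_s(T_y\eta,z+y)=\Em\,\phi(X_s+y)$. The sum of $\phi(X_s+y)$ over
$y\in\Zm^{d-2}$ is at most one, and it vanishes unless the second coordinate of
$X_s$ is equal to $x$. This requires at least $|x-x'|$ jumps of the discrepancy.
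Its total jump rate is at most $2$, and the second bound in (\ref{u-bds})
follows. $\Box$

\subsection{The variance bound}

Let $\mu_0\in\cM$ be a product measure, and let $\mu_t=\mu_0S(t)$. We use the
standard decomposition of the variance into the contribution of the initial data
and that of the clocks:
\begin{equation}\label{var-id}
\Var_{\mu_t}(F)=\Var_{\mu_0}(f_t)+\int_0^t\int\Gamma(f_s)\,d\mu_{t-s}\,ds,
\end{equation}
where
\[
\Gamma(f)=L(f^2)-2fLf
=\sum_{z,w}p(w)\,\eta(z)(1-\eta(z+w))\big[f(\eta^{z,z+w})-f(\eta)\big]^2 .
\]
To justify it, recall that the continuous functions with
$\sum_z\sup_\eta|f(\eta\cup z)-f(\eta\setminus z)|<\infty$ form an algebra. This
algebra lies in the domain of the generator, which is given on it by (\ref{gen}),
and it is preserved by $S(s)$ with bounds that are locally uniform in $s$
\cite[Theorem I.3.9]{L85}. Hence
\[
\frac{d}{ds}\int f_s^2\,d\mu_{t-s}=-\int\Gamma(f_s)\,d\mu_{t-s},
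\]
and (\ref{var-id}) follows because $\int f_t\,d\mu_0=\int F\,d\mu_t$. The last
lemma bounds the two terms of (\ref{var-id}).

\begin{lemma}\label{lem-energy}
For every $\nu\in\cM$ and every $s\ge0$,
\begin{equation}\label{gamma-bd}
\int\Gamma(f_s)\,d\nu\le C(1+s)m(s).
\end{equation}
If $\nu\in\cM$ is a product measure, then also
\begin{equation}\label{init-bd}
\Var_\nu(f_s)\le C(1+s)m(s).
\end{equation}
\end{lemma}
{\bf Proof.} If $\eta(z)=1$ and $\eta(z+w)=0$, then
\[
f_s(\eta^{z,z+w})-f_s(\eta)=u_s(\eta\setminus z,z+w)-u_s(\eta,z).
\]
Both terms on the right lie in $[0,m(s)]$ by Lemma \ref{lem-decay}. Therefore
\begin{equation}\label{gamma-lin}
\Gamma(f_s)\le m(s)\sum_wp(w)\sum_z\eta(z)(1-\eta(z+w))
\big[u_s(\eta,z)+u_s(\eta\setminus z,z+w)\big].
\end{equation}
Fix $w$ with $p(w)>0$ and a site $z_0=(k,x',0)$, and consider the terms of the
inner sum with $z=z_0+y$, $y\in\Zm^{d-2}$. In the integral of each such term we
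replace $\eta$ by $T_y\eta$, which does not change $\nu$. The sum of these
integrals becomes
\[
\int\eta(z_0)(1-\eta(z_0+w))\sum_y\big[u_s(T_y\eta,z_0+y)
+u_s(T_y(\eta\setminus z_0),z_0+w+y)\big]d\nu .
\]
By the second bound in (\ref{u-bds}), this is at most
\[
\nu\{\eta(z_0)=1,~\eta(z_0+w)=0\}\,\big[q_s(x-x')+q_s(x-x'-w_2)\big].
\]
Since $|w_1|\le1$, the probability here is at most $Ce^{-\beta|k|}$ by
(\ref{tails}). We sum over $k$, then over $x'$ using (\ref{q-sum}), and finally
over $w$ with the weights $p(w)$. In view of (\ref{gamma-lin}), this gives
(\ref{gamma-bd}).

Now let $\nu$ be a product measure, with density $\rho_z$ at the site $z$. The
Efron--Stein inequality \cite{ES} and the first bound in (\ref{u-bds}) give
\[
\Var_\nu(f_s)\le\sum_z\rho_z(1-\rho_z)\int u_s(\eta,z)^2\,d\nu
\le m(s)\sum_z\rho_z(1-\rho_z)\int u_s(\eta,z)\,d\nu .
\]
At the level $k$ we have $\rho_z(1-\rho_z)\le Ce^{-\beta|k|}$, by (\ref{tails}).
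As above, the sum of $\int u_s(\eta,z)\,d\nu$ over the sites $z=(k,x',y)$ with $k$
and $x'$ fixed is at most $q_s(x-x')$. Summing over $k$ and $x'$, we obtain
(\ref{init-bd}). $\Box$

All the measures $\mu_{t-s}$ belong to $\cM$. Hence (\ref{var-id}) and Lemma
\ref{lem-energy} give
\[
\Var_{\mu_t}(F)\le C(1+t)m(t)+C\int_0^t(1+s)m(s)\,ds
\le C(1+t)m(t)+C\eps(|B|).
\]
The first term on the right is also controlled by $\eps(|B|)$, because $m$ is
non-increasing. Indeed, for $t\ge1$ we have
$\eps(|B|)\ge m(t)\int_0^t(1+s)\,ds\ge(1+t)m(t)/2$. For $t\le1$ we have
$(1+t)m(t)\le2/|B|$, while $\eps(|B|)\ge m(1)\ge1/(e|B|)$, since $g(1)\ge e^{-1}$.
Thus $\Var_{\mu_t}(F)\le C\eps(|B|)$ for all $t\ge0$. Letting $M\to\infty$
completes the proof of Theorem \ref{thm-var}. $\Box$

\end{document}
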